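# Closing and counting flat strips on nonpositively curved surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rodriguez Hertz stated in 2003 that, on a closed nonpositively curved surface of genus at least two, every flat strip closes up to a cylinder, and that these cylinders lie in finitely many homotopy classes. We prove the first assertion by a single extremal choice. We prove the second for smooth metrics ($C^{10}$ suffices) by applying the Poincaré inequality to one explicit function. The same proof shows that every zero-curvature geodesic is closed. Some smoothness is necessary: the second assertion is false for $C^2$ metrics, which the original paper allows.

## 1. Introduction

Let $S$ be a closed connected oriented surface of genus at least two, with a $C^k$ metric, $k\ge2$, of curvature $K\le0$. Let $X$ be its universal cover.

A *flat strip* is a region of $X$ isometric to $\mathbb R\times[0,w]$ with $w>0$. A complete geodesic of $X$ is *flat* if $K=0$ along it. It is *periodic* if it projects to a closed geodesic. Its *class* is then the free homotopy class of that closed geodesic, traversed once, up to orientation.

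The main theorem of Rodriguez Hertz [RH], whose standing hypothesis is $k\ge2$, makes two assertions.

- **Closing.** The geodesics in a flat strip are periodic and have the same class.
- **Finiteness.** Only finitely many classes arise from flat strips.

### Previous results

The simplest proof of Closing known to me is due to Cao and Xavier [CX]. See [WLW, §4.1] for an account and [CS, §3] for a variant. It rests on the observation that two strips crossing at a small angle contain a long rectangle wider than either. A similar idea appears for polygonal billiards in [GKT].

The only general argument for Finiteness known to me is the one in [RH], and it has a gap. It excludes dense holonomy groups by asserting that no holomorphic map with nonvanishing derivative sends the upper half-plane onto $\mathbb C$. But $h(z)=3z^5-10z^3+15z$ is such a map. Indeed $h'=15(z^2-1)^2$, and the roots of $h(z)=c$ sum to zero and are not all real.

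Wu [W] proved Finiteness for smooth metrics when $\{K<0\}$ has finitely many components. Under that hypothesis he also showed that all flat geodesics are periodic and lie in finitely many classes. Whether this always holds is Problem 1 of [RH]; see also [BM, §6.2]. The recent proof of ergodicity by Rodriguez Hertz, Rodriguez Hertz and Wu [RRW] attributes this question to Katok and records it as open for smooth metrics. Qiu [Q] constructed a nonperiodic flat geodesic for a $C^{3,1/3}$ metric.

### Results of this paper

**Theorem A.** *For every $k\ge2$, Closing holds. For each $w>0$, the flat strips of width at least $w$ give finitely many classes.*

**Theorem B.** *If $k\ge10$, every flat geodesic is periodic, and the flat geodesics lie in finitely many classes. In particular, Closing and Finiteness hold for all smooth metrics.*

**Theorem C.** *There is a $C^2$ metric with $K\le0$ on the surface of genus two whose flat strips give infinitely many classes.*

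Thus the theorem of [RH] is true for smooth metrics, but cannot be proved for $k=2$. I do not decide Finiteness for $3\le k\le9$.

Theorems B and C are, to my knowledge, new. The proof of Theorem B (§§4–5) is independent of Theorem A. It uses convexity, Stokes' formula and the Poincaré inequality. It needs no conformal coordinates, holonomy or classification of plane isometry groups, and no hypothesis on $\{K<0\}$.

For Theorem A only the proof is new. It keeps the Cao–Xavier observation, but maximizes width among accumulating strips. This removes the explicit rectangles and the distinction between periodic and nonperiodic strips.

Two further credits are due. A function that vanishes where $K<0$ and has small gradient must be small. This principle also drives [RRW], where the gradient is estimated by Fourier analysis and heat flow. The last step of §5 is an obstruction due to Ruggiero [R], which we reprove.

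## 2. Preliminaries

Let $\Gamma$ be the deck group and let $D=\operatorname{diam}S$. Geodesics have unit speed, and convergence of geodesics means convergence of initial vectors. We use the following standard facts [BH, Chapter II.2].

- Distinct geodesics of $X$ meet at most once.
- The distance to a geodesic is a convex function.
- Call two geodesics *parallel*, written $\parallel$, if they stay at bounded distance. The union $P(\gamma)$ of the geodesics parallel to $\gamma$ is isometric to the product of $\mathbb R$ with a closed interval, possibly a point.

Let $W(\gamma)$ be the width of $P(\gamma)$. By Gauss–Bonnet there is $q\in S$ with $K(q)<0$. Every closed ball of radius $D$ in $X$ contains a lift of $q$, so $W(\gamma)\le2D$.

Suppose $M\in\Gamma\setminus\{1\}$ and $M\gamma\parallel\gamma$. Then $M$ preserves $P(\gamma)$. It preserves orientation and has no fixed point, so it translates $P(\gamma)$ along its lines. All these lines therefore have the same stabilizer. Hence:

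$$\text{if } M\gamma\parallel\gamma \text{ for some } M\ne1,\text{ the geodesics of }P(\gamma)\text{ are periodic and have the same class.}\tag{1}$$

Let $\mathcal G$ be a closed $\Gamma$-invariant set of geodesics. Call $\gamma\in\mathcal G$ *bad* if it is a limit of members of $\mathcal G$ that are not parallel to it.

**Lemma 1.** *Suppose $\mathcal G$ has no bad member. Then the conclusion of (1) holds for every $\gamma\in\mathcal G$, and only finitely many classes occur.*

*Proof.* Fix a closed ball $B$ of radius $D$. By compactness, the members of $\mathcal G$ meeting $B$ fall into finitely many parallel families. The translates of $B$ cover $X$. So for each $\gamma\in\mathcal G$ there are infinitely many $M\in\Gamma$ such that $M\gamma$ meets $B$. Two of these give parallel geodesics, and (1) applies. Each of the finitely many families gives one class. ∎

## 3. Proof of Theorem A

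Fix $w>0$. Let $\mathcal G$ be the set of midlines of flat strips of width $2w$. It is closed and $\Gamma$-invariant. By Lemma 1, it suffices to show that it has no bad member.

Suppose it has one. Since $W$ is bounded, we can choose a bad $\gamma$ such that

$$W(\gamma)+w>W(\gamma')\quad\text{for every bad }\gamma'.$$

Let $\gamma_n\to\gamma$, with $\gamma_n\in\mathcal G$ not parallel to $\gamma$. The line $\gamma$ is interior to the Euclidean strip $P(\gamma)$. So for large $n$, $\gamma_n$ crosses an edge $\ell$ of $P(\gamma)$ at a point $x_n$, at an angle tending to $0$.

Choose $M_n\in\Gamma$ with $M_nx_n$ bounded. After reparametrizing and passing to a subsequence, $M_n\gamma\to\alpha\in\mathcal G$, while $M_n\gamma_n$ and $M_n\ell$ converge to the same geodesic $\beta\in\mathcal G$. The strips $M_nP(\gamma)$ converge to a flat strip of width $W(\gamma)$ that contains $\alpha$ and has $\beta$ as an edge.

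Since $\beta\in\mathcal G$, this strip extends a further distance $w$ beyond $\beta$. Thus $W(\alpha)=W(\beta)\ge W(\gamma)+w$, and neither $\alpha$ nor $\beta$ is bad. For large $n$ we get

$$M_n\gamma_n\parallel\beta\parallel\alpha\parallel M_n\gamma,$$

a contradiction. ∎

## 4. Curvature near a nonperiodic geodesic

In this section $k\ge2$ suffices. The letters $c,C$ denote positive constants that depend only on $S$ and may change from line to line.

**Proposition 2.** *There are $c,r_0>0$ such that, for every nonperiodic geodesic $\gamma$ and every $0<r\le r_0$,*

$$\sup\{|K(z)|:d(z,\gamma)\le7r\}\ge c\,r^8 .$$

Here is the idea. Let $u,v$ be bump functions of the signed distances to two Euclidean lines crossing at angle $\theta$. Then

$$\int\langle\nabla u,\nabla v\rangle=\cot\theta\int du\wedge dv=0 .$$

So if we wrap a tent of length $L$ around $S$ along $\gamma$, its transverse self-crossings cost almost no Dirichlet energy. Nearly parallel returns do cost energy, but they are rare. The Poincaré inequality, however, forces energy of order $L^2$.

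### Setup

Use Fermi coordinates on $X$. Thus $s(z)$ is the signed distance from $z$ to $\gamma$, and $\gamma(t(z))$ is the nearest point of $\gamma$. The metric is $J^2dt^2+ds^2$, where $J_{ss}=-KJ$, and $J=1$, $J_s=0$ on $\gamma$. Hence $J\ge1$, and $s$ and $t$ are 1-Lipschitz.

The function $s$ is $C^2$, and $|\nabla^2s|=|J_s/J|$. The quotient $J_s/J$ has the sign of $s$, and its $s$-derivative is at most $|K|$. Therefore

$$|\nabla^2s(z)|\le|s(z)|\,\sup\{|K(z')|:|s(z')|\le|s(z)|\}.\tag{2}$$

Assume that $0<\delta\le r^5$ and

$$|K|\le\delta^2/r^2\quad\text{on }\{|s|\le7r\}.\tag{3}$$

We shall show that $\delta\ge cr^5$, which proves the proposition. We take $r_0$ small throughout.

Fix $\rho>0$ such that $K$ is bounded away from $0$ on the ball $B(q,2\rho)$, and put $U=B(q,\rho)$. Since $|K|\le r^8$ on $\gamma$, the projection of $\gamma$ misses $B(q,2\rho)$. So

$$|s|\ge\rho>4r\quad\text{on the preimage of }U.\tag{4}$$

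For $M\in\Gamma$, let $s_M=s\circ M$, the signed distance to $M^{-1}\gamma$. Let $\theta_M\in\mathbb R/2\pi\mathbb Z$ be the oriented angle from $\nabla s$ to $\nabla s_M$. Deck transformations preserve oriented angles, so

$$\theta_{NM^{-1}}(Mz)=\theta_N(z)-\theta_M(z).\tag{5}$$

By (2) and (3),

$$|\nabla\theta_M|\le|\nabla^2s|+|\nabla^2s_M|\le14\,\delta^2/r\quad\text{where }|s|,|s_M|\le7r.\tag{6}$$

In particular, $\theta_M$ changes by less than $\delta$ along a path of length at most $4r$ in that region.

### Nearly parallel returns are rare

**Lemma 3.** *Suppose $M\ne1$, $|s(z)|\le r$, $|s(Mz)|\le r$ and $|\theta_M(z)|\le\delta$. Then*

$$p:=|t(Mz)-t(z)|\ge c\,r^2/\delta .$$

*Proof.* **Step 1: $\gamma$ and $M\gamma$ separate slowly.** Put $\tau_0=t(z)$ and $y(\tau)=s_M(\gamma(\tau))$. Then $|y(\tau_0)|\le2r$, and $|\theta_M|\le2\delta$ at $\gamma(\tau_0)$.

The function $|y|$ is convex. It is unbounded by (1), since $\gamma$ is not periodic. Changing the signs of $t$ and $s$ if necessary, we may assume that $y$ is nonnegative, nondecreasing and unbounded on $[\tau_0,\infty)$. Choose $\tau_0\le\tau_1<\tau_2$ with $y(\tau_1)=2r$ and $y(\tau_2)=3r$.

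On $[\tau_0,\tau_2]$ we have $y'=|\sin\theta_M|$, and (2) gives $y''\le(\delta/r)^2y$. So $y'^2-(\delta/r)^2y^2$ is nonincreasing, and $y'^2\le4\delta^2+9\delta^2$. Using continuity of $\theta_M$, we get

$$|\theta_M|\le4\delta\ \text{ on }\gamma([\tau_0,\tau_2]),\qquad \tau_2-\tau_1\ge\frac r{4\delta}.$$

**Step 2: $M$ moves this segment by about $p$.** The function $T(\tau)=t(M\gamma(\tau))$ increases on $[\tau_0,\tau_2]$, because $T'$ has the sign of $\cos\theta_M$. The point $M\gamma(\tau)$ is at distance $y(\tau)$ from $\gamma(T(\tau))$. The triangle inequality gives

$$|T(\tau)-T(\tau_0)-(\tau-\tau_0)|\le5r,\qquad |T(\tau_0)-\tau_0|\le p+r .$$

Hence $d(\gamma(\tau),M\gamma(\tau))\le p+9r$ on $[\tau_0,\tau_2]$.

**Step 3: $M$ pushes a lift of $q$ towards $\gamma$, but not across it.** Let $m=(\tau_1+\tau_2)/2$. Choose a lift $q_0$ of $q$ within distance $D$ of the point $(t,s)=(m,-D)$, and put $q_j=M^jq_0$. Then

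$$-2D\le s(q_0)\le0,\qquad |t(q_0)-m|\le D,\qquad d(q_j,q_{j+1})\le p+9r+4D .$$

We claim that if $t(q_j)\in[\tau_1,\tau_2]$ and $s(q_j)\le0$, then

$$s(q_j)+2r\le s(q_{j+1})<0.\tag{7}$$

Follow the perpendicular from $\gamma(t(q_j))$ to $q_j$. Its length is $-s(q_j)$, which exceeds $4r$ by (4). Along it, $s_M$ starts in $[2r,3r]$ and ends at $s(q_{j+1})$. The first inequality follows because $s_M$ is 1-Lipschitz.

On the initial piece of length $4r$, (6) gives $|\theta_M|\le5\delta$. So $s_M$ decreases at the rate $\cos\theta_M>3/4$ and becomes negative. The perpendicular cannot meet $M^{-1}\gamma$ twice, so $s_M$ stays negative. This proves (7).

Since $s(q_0)\ge-2D$, (7) forces $t(q_j)\notin[\tau_1,\tau_2]$ for some $0\le j\le D/r$. Therefore

$$\frac r{8\delta}\le|t(q_j)-m|\le D+\frac Dr\,(p+9r+4D).$$

As $r^2/\delta\ge r^{-3}$ is large, this gives $p\ge r^2/(9D\delta)$. ∎

### Transverse crossings cost almost nothing

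Put $L=\delta^{-3}$ and define

$$u=\max\Bigl(0,\ r-|s|-\frac{r|t|}L\Bigr),\qquad R=\{u>0\},\qquad \omega(\theta)=\frac{\delta^2}{\sin^2\theta+\delta^2}.$$

By (2) and (3), $1\le J\le2$ on $R$. So

$$\operatorname{area}R\le4rL,\qquad \int_Xu\ge\tfrac23r^2L.\tag{8}$$

**Lemma 4.** *For every $M\in\Gamma$,*

$$\int_X\langle\nabla u,\nabla(u\circ M)\rangle\le C\int_{R\cap M^{-1}R}\omega(\theta_M).$$

*Proof.* Write $v=u\circ M$ and $\theta=\theta_M$. In place of $\cot\theta$ we use

$$h(\theta)=\frac{\sin\theta\cos\theta}{\sin^2\theta+\delta^2}.$$

Direct computation gives

$$\cos\theta-h\sin\theta=\omega\cos\theta,\qquad|h|\le1/\delta,\qquad|h'|\le3\omega/\delta^2,\qquad\omega\ge\delta^2/2 .$$

All the integrands below vanish almost everywhere outside $R\cap M^{-1}R$. Almost everywhere inside it,

$$\nabla u=\pm\nabla s+O(\delta^3),\qquad\nabla v=\pm\nabla s_M+O(\delta^3).$$

Since $ds\wedge ds_M=\sin\theta\,dA$, it follows that

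$$\langle\nabla u,\nabla v\rangle\,dA-h(\theta)\,du\wedge dv=\bigl(\pm\omega\cos\theta+O(\delta^2)\bigr)dA=O(\omega)\,dA .$$

The functions $u\,h(\theta)$ and $v$ are Lipschitz and compactly supported. By Stokes' formula, $\int d(u\,h(\theta))\wedge dv=0$. That is,

$$\int h(\theta)\,du\wedge dv=-\int u\,h'(\theta)\,d\theta\wedge dv .$$

By (6), the last integrand has size at most $r\cdot(3\omega/\delta^2)\cdot(14\delta^2/r)\cdot2=84\,\omega$. ∎

### Proof of Proposition 2

The locally finite sum $F=\sum_{M\in\Gamma}u\circ M$ defines a Lipschitz function on $S$, with $\int_SF=\int_Xu$. By (4) it vanishes on $U$. If $\bar F$ is its mean, the Poincaré inequality gives

$$\operatorname{area}(U)\,\bar F^2\le\int_S(F-\bar F)^2\le C\int_S|\nabla F|^2.$$

Unfolding the last integral and using (8) and Lemma 4, we obtain

$$c\,r^4L^2\le\int_S|\nabla F|^2=\sum_M\int_X\langle\nabla u,\nabla(u\circ M)\rangle\le C\int_R\ \sum_{M:\,Mz\in R}\omega(\theta_M(z))\,dA(z).\tag{9}$$

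Fix $z\in R$. Consider the $M$ for which $Mz\in R$ and $\theta_M(z)$ lies in a given arc of length at most $\delta$. By (5) and Lemma 3, the numbers $t(Mz)\in[-L,L]$ are $cr^2/\delta$-separated. So there are at most $CL\delta/r^2$ such $M$.

Cut the circle into such arcs, moving in steps of $\delta$ away from $0$ and $\pi$. On the $j$th arc from either point, $\omega\le C/j^2$. Hence the inner sum in (9) is at most $CL\delta/r^2$, and

$$c\,r^4L^2\le C\cdot rL\cdot L\delta/r^2 .$$

Thus $\delta\ge cr^5$. ∎

## 5. Proof of Theorem B

Now $K$ is $C^8$. Let $\mathcal G$ be the set of flat geodesics. By Lemma 1 it suffices to show that none is bad. Suppose that flat geodesics $\gamma_n$ converge to $\alpha$ and are not parallel to it. Use Fermi coordinates $(t,s)$ about $\alpha$.

**Step 1: $\alpha$ is periodic.** Each $\gamma_n$ meets $\alpha$ at most once. So for every $t$, with at most one exception, the function $s\mapsto K(t,s)$ has infinitely many zeros accumulating at $0$. By Rolle's theorem and continuity, $\partial_s^jK(t,0)=0$ for all $t$ and all $j\le8$.

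The eighth derivative of $K$ along geodesics is a uniformly continuous function on the unit tangent bundle of $S$. Taylor's formula therefore gives $K(t,s)=o(s^8)$, uniformly in $t$. By Proposition 2, $\alpha$ is periodic. So some $A\in\Gamma$ acts by $A(t,s)=(t+\ell,s)$ with $\ell>0$.

**Step 2: a flat geodesic spirals around $\alpha$.** The functions $d(\gamma_n(\tau),\alpha)$ are convex and unbounded, and they tend to $0$ on compact sets. Pass to a subsequence and reverse time if necessary. Then they take the value $3D$ at times $\tau_n\to-\infty$.

Use powers of $A$ to move the points $\gamma_n(\tau_n)$ into a compact set, and take a limit. We obtain a flat geodesic $\beta$ such that $b(\tau)=d(\beta(\tau),\alpha)$ satisfies

$$b(0)=3D,\qquad b(\tau)\le3D\quad(\tau\ge0).$$

Since $W(\alpha)\le2D$, $\beta$ is not parallel to $\alpha$. In particular $A\beta\ne\beta$, since otherwise $b$ would be periodic.

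**Step 3: this is impossible** (Ruggiero's obstruction). By convexity, $b$ is nonincreasing and $b'\to0$. Also $b>0$, because $\beta\neq\alpha$. As $J$ is bounded on $\{|s|\le3D\}$, the speed $|dt/d\tau|$ along $\beta$ eventually lies between two positive constants.

So the forward end of $\beta$ is a graph $s=\varphi(t)$, with $\varphi$ bounded and monotone. The forward end of $A\beta$ is the graph $s=\varphi(t-\ell)$. For large $\tau$,

$$y(\tau):=d(\beta(\tau),A\beta)\le|\varphi(t)-\varphi(t-\ell)|,\qquad t=t(\beta(\tau)).$$

The integral of the right side telescopes, so $\int_0^\infty y<\infty$. Being convex, $y$ is nonincreasing, and $y,y'\to0$. Moreover $y>0$, because $A\beta\ne\beta$.

The function $K$ attains its maximum $0$ along $A\beta$, so $|K(z)|\le C\,d(z,A\beta)^2$. Applying (2) to $A\beta$ gives $y''\le Cy^3$. Thus $y'^2-Cy^4/2$ is nondecreasing with limit $0$, and so

$$0\le-y'/y\le\sqrt C\,y .$$

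The right side is integrable, so $\log y$ is bounded on $[0,\infty)$. This contradicts $y\to0$. ∎

## 6. Proof of Theorem C

We send a parallel beam of billiard trajectories into a narrowing corridor. At each of infinitely many stages, one part of the beam hits a wall perpendicularly, and another part passes on.

### The corridor

Let $a:\mathbb R\to[0,4]$ be smooth, even and 1-periodic, with $\int_0^1a=1$ and $a=0$ within distance $1/4$ of $\mathbb Z$. For a convex nonincreasing function $H$ with $H(0)=0$, consider the metric

$$f^2dx^2+dy^2,\qquad f=1+a(x)H(y).$$

Its curvature is $-aH''/f\le0$. Within distance $1/4$ of the lines $x\in\mathbb Z$ it is Euclidean, whatever $H$ is. Reflections in these lines are isometries, so geodesics fold to billiard trajectories in the corridor $0\le x\le1$.

A geodesic at angle $\phi\in(-\pi/2,\pi/2)$ to the horizontal satisfies

$$\frac{dy}{dx}=f\tan\phi,\qquad\frac{d\phi}{dx}=a(x)H'(y).\tag{10}$$

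In arclength, $\ddot y=ff_y\dot x^2\le0$. So a rising geodesic has been rising at all earlier times.

Set

$$\phi_1=10^{-3},\qquad m_j=\frac{\phi_j}{64j^2},\qquad\phi_{j+1}=jm_j=\frac{\phi_j}{64j}.$$

We construct integers $n_j$ and closed intervals $I_1<I_2<\cdots$ of lengths $\phi_j/4$. The function $H$ will have slope $-m_j$ between $I_j$ and $I_{j+1}$. In particular $1/2\le f\le1$ for $0\le y\le1$.

Let $\mathcal B_j$ be the beam of geodesics that cross $x=n_j$ at angle $\phi_j$ and at a height in $I_j$. Since $\frac14\tan\phi_j>|I_j|$, we have:

$$\mathcal B_j\text{ rises through the band }y\in I_j\text{ inside the Euclidean region }|x-n_j|<\tfrac14.\tag{11}$$

### The induction

Start with $n_1=0$, $I_1=[0,\phi_1/4]$, and $H(y)=-m_1y$ for $y\le\max I_1$.

Suppose $H$ is defined up to $\max I_j$. Extend it provisionally with slope $-m_j$. By (10) and (11), all geodesics of $\mathcal B_j$ have the same angle $\phi(x)$, which drops by exactly $m_j$ per period. They arrive horizontally at $x=N_j:=n_j+64j^2$, having risen by at most $128j^2\phi_j$.

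By (10), the height difference $\Delta$ of two of them satisfies $\Delta'=\Delta\,\phi'\tan\phi$. So $\Delta\cos\phi$ is constant. Their heights at $x=N_j$ therefore fill an interval $[b_j,b_j+w_j]$, where

$$b_j>\max I_j,\qquad w_j=|I_j|\cos\phi_j\ge\phi_j/5 .$$

Put $n_{j+1}=N_j-j$. At $x=n_{j+1}$ the angle is $jm_j=\phi_{j+1}$, and the remaining rise is at most $2j\phi_{j+1}=\phi_j/32$. So the heights there cover $[b_j,b_j+\phi_j/6]$. This interval contains

$$I_{j+1}:=b_j+\phi_j/8+[0,\phi_{j+1}/4].$$

Keep $H$ below $I_{j+1}$. In the interior of $I_{j+1}$, raise $H'$ smoothly from $-m_j$ to $-m_{j+1}$, with

$$0\le H''\le2m_j/|I_{j+1}|=8/j .$$

By (11), neither this change nor any later one affects $\mathcal B_{j+1}$ up to $x=n_{j+1}$. Hence $\mathcal B_{j+1}\subset\mathcal B_j$.

Let $\mathcal C_j\subset\mathcal B_j$ consist of the geodesics that reach $x=N_j$ at heights in $(b_j,b_j+\phi_j/8)$. They stay below $I_{j+1}$, so they are also unaffected. Each of them hits a wall perpendicularly.

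We have $\min I_{j+1}-\min I_j\le129j^2\phi_j$, and $\sum_j129j^2\phi_j<1/2$. So the whole induction takes place in $0\le y<1$, and the intervals converge to a point $y_\infty<1$. Both $H'$ and $H''$ tend to $0$ there. Extending $H$ by a constant gives a convex $C^2$ function on $\mathbb R$.

### Closing up the surface

For $y\le0$ we have $f=1+m_1a(x)|y|$. This is the Euclidean metric in normal coordinates outside a convex arc of total curvature $m_1$. So this end of the corridor is a Euclidean sector of angle $m_1$ with its tip removed.

Traced backwards, the trajectories of $\mathcal B_1$ unfold to parallel lines. After finitely many reflections they leave for infinity in a common direction. Cut the sector by a segment perpendicular to that direction, beyond all these reflections. Cut the other end of the corridor along $y=1$.

We obtain a geodesic quadrilateral $Q$. It is flat near its boundary, and its angles are within $m_1$ of $\pi/2$. Every trajectory of $\mathcal C_j\subset\mathcal B_1$ meets $\partial Q$ perpendicularly at both ends, so it is periodic. These trajectories avoid a neighbourhood of the corners that does not depend on $j$.

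The double of $Q$ is a sphere with four cone points of angle close to $\pi$. Take its cyclic triple cover with monodromies $1,1,-1,-1\in\mathbb Z/3$ at these points. By Riemann–Hurwitz, the cover has genus two. Its four cone angles are close to $3\pi$.

Round off each cone point, of angle $2\pi\lambda>2\pi$, using the metric $d\varrho^2+G(\varrho)^2d\psi^2$. Here $G$ is smooth and convex, $G(\varrho)=\varrho$ near $0$, and $G'=\lambda$ for $\varrho\ge\varepsilon$. The result is a $C^2$ metric with $K\le0$. For small $\varepsilon$, the rounding misses all our trajectories.

Each $\mathcal C_j$ lifts to a nonconstant continuous family of closed geodesics. Their lifts to the universal cover are parallel, and so lie in a flat strip. Their least periods are at least $(N_j-1)/2$, because $y$ increases strictly from $x=0$ to $x=N_j-1$. These bounds tend to infinity. Freely homotopic closed geodesics have equal length when $K\le0$, so infinitely many classes occur. ∎
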